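# Random covering by convex sets: the capacity criterion in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Dvoretzky and Mandelbrot covering problems for convex sets in every dimension. A compact set is almost surely covered by random translates of convex sets if and only if it has zero capacity for the second-moment kernel. The convex sets may have arbitrary shapes, eccentricities and orientations. In the Poisson model, the probability of non-covering equals the capacity up to a factor depending only on the dimension.

## 1. Introduction

### Previous results

Dvoretzky [5] asked when randomly placed arcs cover the circle, and Mandelbrot [12] asked when Poisson intervals cover the line. Shepp [15] answered both questions. Fitzsimmons, Fristedt and Shepp [7] identified the uncovered set, called the random cutout set, as the closed range of a subordinator. Foucart and Yuan [9] recovered this by realizing it as the closed zero set of a Markov process, the extremal shot noise.

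Kahane [10] proved that a compact subset of the circle is almost surely covered exactly when a certain capacity vanishes. Anttila and Myllyoja [1] extended this to arbitrary distributions of centres on the line. These results rely on one-dimensional structure.

In dimension $d\ge2$, Billard's second-moment method [4] shows that positive capacity prevents covering. The problem is the converse. Sufficient conditions for covering were given in [3, 6]. To our knowledge, exact criteria were known in two cases:

* Kahane [10] treated homothetic simplices, and left balls and cubes open.
* Zhou [16] recently treated Euclidean balls with uniform centres, when the set to be covered is the whole torus.

We prove the converse for arbitrary convex sets and arbitrary compact targets.

### New results

A *grain* is a nonempty bounded open convex subset of $\mathbb R^d$, and $|g|$ denotes its volume. For a kernel $k$ and a nonempty compact set $K$, put
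$$\operatorname{Cap}_k(K)=\Big(\inf_\sigma\iint k\,d\sigma\,d\sigma\Big)^{-1},$$
where $\sigma$ ranges over probability measures on $K$.

**Theorem 1 (random cutouts).** Let $\nu$ be any $\sigma$-finite Borel measure on grains. Let $\mathcal R=\mathbb R^d\setminus\bigcup(\xi+g)$, where $(\xi,g)$ runs over a Poisson process of intensity $d\xi\,\nu(dg)$. Put
$$k(x,y)=\exp\int|g\cap(g+x-y)|\,\nu(dg).$$
Then, for every nonempty compact $K\subset\mathbb R^d$,
$$\operatorname{Cap}_k(K)\le\mathbb P(\mathcal R\cap K\ne\emptyset)\le C_d\operatorname{Cap}_k(K),$$
where $C_d$ depends only on $d$. Moreover, $\mathcal R=\emptyset$ almost surely if and only if $\int_{|z|<1}k(0,z)\,dz=\infty$.

**Theorem 2 (Dvoretzky covering).** Fix $a<1$ and $\Theta\ge1$. Let $g_1,g_2,\dots$ be grains, each contained in a translate of $[0,a]^d$. Let $\xi_n$ be independent points of $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ with densities between $1/\Theta$ and $\Theta$. Put $A_n=\xi_n+g_n\subset\mathbb T^d$ and $k(x,y)=\exp\sum_n\mathbb P(x,y\in A_n)$.

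1. For nonempty compact $K$, the probability that $K\subset\limsup A_n$ is $1$ if $\operatorname{Cap}_k(K)=0$, and $0$ otherwise.
2. For uniform $\xi_n$, we have $\limsup A_n=\mathbb T^d$ almost surely if and only if
$$\int_{\mathbb T^d}\exp\Big(\sum_n|g_n\cap(g_n+z)|\Big)dz=\infty,$$
with intersections taken in $\mathbb T^d$.
3. Statement 1 also holds for geodesic balls $A_n=B(\xi_n,r_n)$, $r_n\to0$, on any closed Riemannian manifold, under the same assumption on the $\xi_n$.

For sets of bounded eccentricity, such as arbitrarily rotated cubes, only the volumes matter.

**Corollary 3.** In Theorem 2(2), suppose that $|g_n|\to0$ and $\sup_n(\operatorname{diam}g_n)^d/|g_n|<\infty$. Then the criterion is equivalent to
$$\int_0^1\exp\Big(\sum_n|g_n|\big(1-t|g_n|^{-1/d}\big)_+\Big)\,t^{d-1}dt=\infty .$$

### Method

Hitting probabilities are comparable to capacities for percolation on trees [11] and for multiparameter Markov processes [8]. As in [8], we bound the energy of the law of a selected surviving point. Thin grains in unrelated directions provide neither a tree nor a product structure, so we argue by induction on dimension.

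Order the grains from thick to thin. Inside a given grain, the earlier grains have one effective dimension fewer (Section 3). The main step, in Section 6, shows that the best constant is at most a fixed multiple of the best constant for these lower-dimensional problems. From a nearly extremal measure we build a weighted count of surviving pieces that is often of order one. A grain containing such pieces then has a noticeable effect on the count, and orthogonality of martingale differences limits the total of these effects.

Section 5 supplies a "surrogate maximum principle". That notion, and its use in passing from weak to strong inequalities, come from potential theory on products of trees [2, 13]; see also [14]. We prove the version we need by a martingale convexity argument.

## 2. A finite inequality

Let $\Omega\subset\mathbb R^d$ be finite, and let $(A_j)_{j\in J_0}$ be finitely many independent random subsets of $\Omega$. A set *cuts* $S$ if it meets $S$ without containing it.

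The family is *$\Gamma$-regular* if there are norms $\|\cdot\|_j$ on $\mathbb R^d$, with associated diameters $\operatorname{diam}_j$, and numbers $v_j>0$ with $\sum v_j^2\le1/4$, such that for all $x,y\in\Omega$ and $S\subset\Omega$:

* **(R1)** $\operatorname{diam}_jA_j\le1$ almost surely, and $\mathbb P(x\in A_j)\le v_j$.
* **(R2)** $\mathbb P(x\in A_j,\ y\notin A_j)\ge\Gamma^{-1}v_j\min(1,\|x-y\|_j)$.
* **(R3)** $\mathbb P(A_j\text{ cuts }S)\le\Gamma v_j\operatorname{diam}_jS$ whenever $\operatorname{diam}_jS\le2^d$.

No relation between the different norms is assumed.

**Theorem 4.** For a $\Gamma$-regular family and $k(x,y)=\exp\sum_j\mathbb P(x,y\in A_j)$,
$$\mathbb P\Big(\Omega\not\subset\bigcup_jA_j\Big)\le C(d,\Gamma)\operatorname{Cap}_k(\Omega).$$

Sections 2–6 prove this theorem. There, $C$ and $c$ denote positive constants depending only on $d$ and $\Gamma$. Measures are nonnegative, $|\sigma|$ is the total mass of $\sigma$, and $\sigma_B$ is its restriction to $B$. Points are identified with singletons, and a maximum over the empty set is $0$.

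### Potentials

For $J\subset J_0$, nonempty $S\subset\Omega$, and measures $\sigma,\tau$ on $\Omega$, put
$$a_j(S)=\mathbb P(S\subset A_j),\qquad \kappa_J(S)=\prod_{j\in J}(1+a_j(S)),$$
$$U_J^\sigma(S)=\sum_z\kappa_J(S\cup\{z\})\sigma(z),\qquad I_J(\sigma,\tau)=\sum_xU_J^\sigma(x)\tau(x),\qquad I_J(\sigma)=I_J(\sigma,\sigma).$$
The potential $U_J^\sigma(S)$ is at least $|\sigma|$. It increases with $J$ and decreases as $S$ grows. Also put
$$\mathcal R_J=\Omega\setminus\bigcup_{j\in J}A_j,\qquad h_J(F)=\mathbb P(\mathcal R_J\cap F\ne\emptyset),\qquad Z_J^\sigma=\sum_{x\in\mathcal R_J}\frac{\sigma(x)}{h_J(x)}.$$
Thus $\mathbb EZ_J^\sigma=|\sigma|$. We omit $J$ when it is understood.

Let $\mathcal E_S$ be the event that no $A_j$ with $j\in J$ contains $S$. Then
$$h(S)\le\mathbb P(\mathcal E_S)\le\frac1{\kappa(S)},\qquad \mathbb E[Z^\tau\mid\mathcal E_S]\le5U^\tau(S),\qquad \mathbb E(Z^\sigma)^2\le5I(\sigma).\tag{1}$$
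The first assertion follows from $1-t\le1/(1+t)$. For the second, $\mathbb P(z\in\mathcal R\mid\mathcal E_S)/h(z)$ is the product of the factors
$$1+\frac{a_j(S\cup\{z\})-a_j(S)a_j(z)}{(1-a_j(S))(1-a_j(z))}\le1+a_j(S\cup\{z\})+6v_j^2,$$
and $e^{6/4}<5$. The third assertion follows from the second, applied to singletons.

### Systems and cells

A *system* is a pair $(K,J)$ with $\emptyset\ne K\subset\Omega$ and $J\subset J_0$. Its *cells* are the nonempty sets $Q\subset K$, with weights
$$\pi(Q)=\pi_{K,J}(Q)=\sum_{T\subset J}\mathbb P\Big(K\cap\bigcap_{j\in T}A_j=Q\Big).$$
Expanding the product defining $\kappa$ gives, for nonempty $S\subset K$ and measures on $K$,
$$\kappa(S)=\sum_{Q\supset S}\pi(Q),\qquad U^\sigma(S)=\sum_{Q\supset S}\pi(Q)\sigma(Q),\qquad I(\sigma,\tau)=\sum_Q\pi(Q)\sigma(Q)\tau(Q).\tag{2}$$
In particular, $I$ is positive semidefinite.

A measure $\mu$ on $K$ is *dominated* if $\mu(F)\le h(F)$ for all $F\subset K$. Such a measure has mass at most $1$, and its restrictions are dominated. Let $D(K,J)\in(0,\infty)$ be the least constant $D$ such that
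$$I(\mu)\le D|\mu|\qquad\text{for every dominated }\mu.$$

Given $F\subset K$, select a point of $F\cap\mathcal R$ by any rule whenever this set is nonempty. The sub-probability law $\mu$ of the selected point is dominated and has mass $h(F)$. Hence $h(F)\le D|\mu|^2/I(\mu)$. Since $k(x,y)\le e^{1/8}\kappa_{J_0}(\{x,y\})$, **Theorem 4 follows once we prove $D(K,J)\le C$ for every system.**

## 3. Sections and dimension

Order $J$ and label it $1,\dots,n$. Put $J_i=\{1,\dots,i-1\}$ and $p_i(B)=\mathbb P(K\cap A_i=B)$, and let $\mathcal F_i$ be generated by $A_1,\dots,A_i$. The *sections* for this order are the systems $(B,J_i)$ with $B\ne\emptyset$ and $p_i(B)>0$. Sums over $i,B$ run over sections.

Sorting the sets $T$ by their last element gives
$$\pi(Q)=\mathbf 1_{Q=K}+\sum_{i,\,B\supset Q}p_i(B)\,\pi_{B,J_i}(Q).\tag{3}$$
Consequently, for $\sigma$ on $K$ and nonempty $S\subset K$,
$$U^\sigma(S)=|\sigma|+\sum_{i,\,B\supset S}p_i(B)U_{J_i}^{\sigma_B}(S),\qquad I(\sigma)=|\sigma|^2+\sum_{i,B}p_i(B)I_{J_i}(\sigma_B).\tag{4}$$

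Let $\mathcal S_0$ be the class of systems with $\operatorname{diam}_jK\le2^d$ for all $j\in J$. For $r\ge1$, let $\mathcal S_r$ be the class of systems admitting an order for which every section belongs to $\mathcal S_{r-1}$.

**Lemma 5.** Every system belongs to $\mathcal S_d$.

*Proof.* An *$m$-frame* for $(K,J)$ consists of vectors $e_1,\dots,e_m$ and linear forms $\ell_1,\dots,\ell_m$ such that:

* $\ell_p(e_p)=1$, $\ell_p(e_q)=0$ for $p<q$, and $|\ell_p(e_q)|\le1$ for $p>q$;
* $|\ell_p(x-y)|\le1$ for $x,y\in K$;
* $\|e_p\|_j\le1$ for $j\in J$.

Every system has a $0$-frame. We show by downward induction that a system with an $m$-frame belongs to $\mathcal S_{d-m}$.

If $m=d$, the $e_q$ form a basis. For $x,y\in K$, write $x-y=\sum t_qe_q$. Applying $\ell_p$ gives $|t_p|\le1+\sum_{q<p}|t_q|$. Thus $\|x-y\|_j\le\sum|t_q|<2^d$ for all $j\in J$.

If $m<d$, the space $V=\bigcap_p\ker\ell_p$ is nonzero. Order $J$ so that
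$$\beta_j=\max\{\|e\|_j:e\in V,\ |e|=1\}$$
is nondecreasing. Given $i$, choose $e_{m+1}\in V$ with $|e_{m+1}|=1/\beta_i$ and $\|e_{m+1}\|_i=1$. Then $\|e_{m+1}\|_j\le1$ for $j<i$.

By Hahn–Banach there is a linear form with $\ell_{m+1}(e_{m+1})=1$ and $|\ell_{m+1}|\le\|\cdot\|_i$. It satisfies $|\ell_{m+1}(e_q)|\le1$ for $q\le m$. By (R1), $|\ell_{m+1}(x-y)|\le1$ for $x,y\in A_i$. So every section $(B,J_i)$ has an $(m+1)$-frame. ∎

## 4. The base case

For $0<\alpha\le1/3$, define $\Phi(z,w)=z^2w^{-\alpha}$ on $\{0\le z\le w\}$, with $\Phi(0,0)=0$. For $w>0$, its second derivative in the direction $(s,t)$ is
$$w^{-\alpha}\Big(2s^2-4\alpha s\frac{zt}w+\alpha(\alpha+1)\frac{z^2t^2}{w^2}\Big)\ge w^{-\alpha}s^2.\tag{5}$$
Thus $\Phi$ is continuous and convex.

Let $M(K,J)$ be the least $M$ such that
$$\sum_Q\pi(Q)\,\sigma(Q)^2\,U^\tau(Q)^{-\alpha}\le M\,\mathbb E\Phi(Z^\sigma,Z^\tau)\tag{6}$$
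for all measures $\sigma$ on $K$ and $\tau\ne0$ on $\Omega$ with $\sigma\le\tau$.

**Lemma 6.** There is $\alpha=\alpha(d,\Gamma)\in(0,1/3]$ such that $D\le C$ and $M\le C$ for every system in $\mathcal S_0$.

*Proof.* If $J=\emptyset$, both constants are at most $1$. Otherwise use the norm $\|z\|=\sum_{j\in J}v_j\|z\|_j$, and write $\operatorname{diam}$ for its diameter.

By Auerbach's lemma there is a basis $b_1,\dots,b_d$ of unit vectors for this norm in which all coordinates of $z$ are bounded by $\|z\|$. Hence $\|z\|_j\le\|z\|\sum_p\|b_p\|_j$, and so $\sum_jv_j\operatorname{diam}_jS\le d\operatorname{diam}S$. With $L=\Gamma d$, (R3) gives
$$\sum_{j\in J}\mathbb P(A_j\text{ cuts }S)\le L\operatorname{diam}S\qquad(S\subset K).\tag{7}$$
For $x\in S\subset K$ and $z\in\Omega$, we have $a_j(\{x,z\})-a_j(S\cup\{z\})\le\mathbb P(A_j\text{ cuts }S)$. Therefore
$$\kappa(\{x,z\})\le e^{L\operatorname{diam}S}\kappa(S\cup\{z\}).\tag{8}$$

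Take a maximal $1$-separated subset of $K$, and assign each point of $K$ to a nearest point of this subset. This partitions $K$ into *blocks* $\Delta$ of diameter at most $2$. By volume comparison, a ball of radius $t$ meets at most $(2t+3)^d$ blocks. Let $n(Q)$ be the number of blocks meeting $Q$.

Fix $x\in K$. Let $A_j^x$, $j\in J$, be independent random sets with laws
$$\frac{\delta_\Omega+\mathbb P(A_j\in\cdot\,,\ x\in A_j)}{1+a_j(x)},$$
and put $Q_x=K\cap\bigcap_jA_j^x$. Expanding the product law shows that $\mathbb P(Q_x=Q)=\pi(Q)/\kappa(x)$ for $Q\ni x$. For a block $\Delta$ and any $y\in\Delta$,
$$\mathbb P(A_j^x\cap\Delta=\emptyset)\ge\tfrac12\big(\mathbb P(x\in A_j,\ y\notin A_j)-\mathbb P(A_j\text{ cuts }\Delta)\big).$$
Since $\|x-y\|_j\le2^d$, (R2) and (7) yield
$$\mathbb P(Q_x\cap\Delta\ne\emptyset)\le\exp\Big(L-\frac{\|x-y\|}{2^{d+1}\Gamma}\Big).$$
Summing over blocks gives $\mathbb P(\operatorname{diam}Q_x\ge t)\le Ce^{-\gamma t}$ for some $\gamma=\gamma(d,\Gamma)>0$. Fix $\alpha=\min(1/3,\gamma/(2L))$. For $x\in\Delta$ we obtain, using (8) in the last step,
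$$\sum_{Q\ni x}\pi(Q)\,n(Q)\,e^{\alpha L\operatorname{diam}Q}\le C\kappa(x)\le C\kappa(\Delta).\tag{9}$$

By Cauchy–Schwarz, $\sigma(Q)^2\le n(Q)\sum_\Delta\sigma(\Delta)\sigma(\Delta\cap Q)$. Hence (9) gives
$$I(\sigma)\le C\sum_\Delta\kappa(\Delta)\sigma(\Delta)^2.$$
If $\sigma$ is dominated, then $\kappa(\Delta)\sigma(\Delta)\le1$ by (1). This proves $D\le C$.

For $x\in Q\cap\Delta$, (8) gives $U^\tau(\Delta)\le U^\tau(x)\le e^{L\operatorname{diam}Q}U^\tau(Q)$. The same use of (9) therefore bounds the left side of (6) by
$$C\sum_\Delta\kappa(\Delta)\sigma(\Delta)^2U^\tau(\Delta)^{-\alpha}.$$
On the other hand, $Z^{\sigma_\Delta}$ vanishes outside $\mathcal E_\Delta$. Jensen's inequality conditionally on $\mathcal E_\Delta$, together with (1), gives
$$\mathbb E\Phi(Z^\sigma,Z^\tau)\ge\sum_\Delta\mathbb E\Phi(Z^{\sigma_\Delta},Z^\tau)\ge\sum_\Delta\kappa(\Delta)\sigma(\Delta)^2\big(5U^\tau(\Delta)\big)^{-\alpha}.$$
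This proves $M\le C$. ∎

The value of $\alpha$ is fixed from now on.

## 5. A surrogate maximum principle

The next lemma says that cells of small potential carry little energy.

**Lemma 7.** There is $M_*=M_*(d,\Gamma)\ge1$ such that, for every system, every measure $\sigma$ on $K$ and every $t>0$,
$$\sum_{Q:\,U^\sigma(Q)\le t}\pi(Q)\sigma(Q)^2\le M_*\,(t|\sigma|)^\alpha I(\sigma)^{1-\alpha}.\tag{10}$$

*Proof.* It suffices to prove $M(K,J)\le C$ for every system. Indeed, (10) then follows from (6) with $\tau=\sigma$, because Hölder's inequality and (1) give
$$\mathbb E(Z^\sigma)^{2-\alpha}\le|\sigma|^\alpha(5I(\sigma))^{1-\alpha}.$$
By Lemmas 5 and 6, it is enough to show that $M(K,J)\le1+10M'$ whenever all sections, for some order, have $M\le M'$.

Take $\sigma,\tau$ as in (6). Put $X_i=Z^\sigma_{\{1,\dots,i\}}$, $W_i=Z^\tau_{\{1,\dots,i\}}$ and $\Phi_i=\Phi(X_i,W_i)$. Both $X$ and $W$ are martingales, and $X_i\le W_i\le2W_{i-1}$. Taylor's formula and (5) give
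$$\mathbb E\Phi_i-\mathbb E\Phi_{i-1}\ge\tfrac14\,\mathbb E\big[(X_i-X_{i-1})^2W_{i-1}^{-\alpha}\big],$$
where the integrand is $0$ if $W_{i-1}=0$.

Put $Y_i(B)=Z_{J_i}^{\sigma_B}$. Then
$$X_{i-1}-X_i=\sum_{x\in\mathcal R_{J_i}}\frac{\sigma(x)}{h_{J_i}(x)}\cdot\frac{\mathbf 1_{x\in A_i}-a_i(x)}{1-a_i(x)}\ge Y_i(K\cap A_i)-2v_iX_{i-1}.$$
So $Y_i(K\cap A_i)^2\le2(X_i-X_{i-1})^2+8v_i^2X_{i-1}^2$. Since $A_i$ is independent of $\mathcal F_{i-1}$,
$$\sum_{i,B}p_i(B)\,\mathbb E\Phi(Y_i(B),W_{i-1})\le8\,\mathbb E\Phi_n+8\sum_iv_i^2\,\mathbb E\Phi_{i-1}\le10\,\mathbb E\Phi_n.$$
Insert (3) into the left side of (6). Use $U_J^\tau\ge|\tau|$ for the first term and $U_J^\tau\ge U_{J_i}^\tau$ for the others, and apply (6) in each section. The result is at most
$$\Phi_0+10M'\,\mathbb E\Phi_n\le(1+10M')\,\mathbb E\Phi_n.\qquad∎$$

**Lemma 8.** Let $D=D(K,J)$, and let $\tau$ be a measure on $K$.

(a) If $U^\tau\ge t>0$ at every point of $F\subset K$, then $h(F)\le DI(\tau)/t^2$.

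(b) $\displaystyle\mathbb E\max_{x\in K\cap\mathcal R}U^\tau(x)^2\le CD\,I(\tau)$.

*Proof.* (a) Let $\mu$ be the law of a point selected in $F\cap\mathcal R$. Then
$$t\,h(F)\le I(\tau,\mu)\le\big(I(\tau)\,D\,h(F)\big)^{1/2}.$$

(b) Let $\mu$ be the law of a point of $K\cap\mathcal R$ maximizing $U^\tau$. It is dominated, and the left side of (b) is $\|U^\tau\|^2$, the squared norm in $L^2(\mu)$.

Let $\lambda$ be the largest eigenvalue of the self-adjoint operator $f\mapsto U^{f\mu}$ on $L^2(\mu)$, so that $I(f\mu)\le\lambda\|f\|^2$. Then
$$\|U^\tau\|^2=I(\tau,U^\tau\mu)\le(\lambda I(\tau))^{1/2}\|U^\tau\|.$$
It remains to prove $\lambda\le CD$.

By Perron–Frobenius, $\lambda$ has a positive eigenfunction $f$ with $\|f\|=1$. For $l\in\mathbb Z$, put
$$E_l=\{2^l\le f<2^{l+1}\},\qquad \sigma_l=f\mu_{E_l},\qquad \varepsilon_l=\int_{E_l}f^2d\mu.$$
Then $\sum\varepsilon_l=1$, and
$$I(\sigma_l)\le4^{l+1}D\mu(E_l)\le4D\varepsilon_l,\qquad I(\sigma_l)\le\lambda\varepsilon_l,\qquad|\sigma_l|\le2^{-l}\varepsilon_l.$$
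If $\sigma_j(Q)>0$, then $Q$ contains a point $x\in E_j$, so $U^{\sigma_l}(Q)\le U^{f\mu}(x)\le\lambda2^{j+1}$. For $j\le l$, Cauchy–Schwarz in (2) and then (10) give
$$I(\sigma_j,\sigma_l)^2\le I(\sigma_j)\sum_{Q:\,\sigma_j(Q)>0}\pi(Q)\sigma_l(Q)^2\le CD\lambda\,2^{-\alpha(l-j)}\varepsilon_j\varepsilon_l.$$
Take square roots and sum over $j,l$. This gives $\lambda=I(f\mu)\le C(D\lambda)^{1/2}$. ∎

## 6. The induction step

**Proposition 9.** If, for some order, every section of $(K,J)$ has $D\le D'$, then $D(K,J)\le C(1+D')$.

*Proof.* Write $D=D(K,J)$.

**Step 1: a nearly extremal measure with bounded potential.** Choose a dominated $\mu$ of mass $m>0$ with $I(\mu)\ge\frac9{16}Dm$. Let $F=\{x\in K:U^\mu(x)\le16D\}$.

Markov's inequality gives $\mu(K\setminus F)\le m/16$, so $I(\mu_{K\setminus F})\le Dm/16$. The triangle inequality for $\sqrt I$ then gives $I(\mu_F)\ge Dm/4$. Put
$$\sigma=\frac{\mu_F}{16D},\qquad s=\frac m{16D},\qquad U=U^\sigma,\qquad u(Q)=\pi(Q)\sigma(Q).$$
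Then $U\le1$ on the support of $\sigma$, and
$$\frac s{64}\le I(\sigma)=\sum_Qu(Q)\sigma(Q)\le|\sigma|\le s.\tag{11}$$
By (10), for every $t>0$,
$$\sum_{Q:\,U(Q)\le t}u(Q)\sigma(Q)\le M_*t^\alpha s.\tag{12}$$

Define $\delta_0,\eta,\delta$ by
$$M_*\delta_0^\alpha=1/128,\qquad \eta=\delta_0/512,\qquad M_*\delta^\alpha=\eta.$$
They depend only on $d$ and $\Gamma$.

By (2), $I(\sigma_Q)\ge\sum_{Q'\subset Q}u(Q')\sigma(Q')$. Also $I(\sigma_Q)\le\sigma(Q)$. Together with (11), and (12) at $t=\delta_0$, this gives
$$4\eta s\le\sum_{Q'}u(Q')\sigma(Q')U(Q')\le\sum_Qu(Q)I(\sigma_Q)\le s.\tag{13}$$

**Step 2: a count of order one.** Call a cell $Q$ *good* if $U(Q)>\delta$, and put
$$F_Q=\{x\in Q:U^{\sigma_Q}(x)\ge\eta\}.$$
By (12), cells that are not good contribute at most $\eta s$ to the last sum in (13). Moreover, $I(\sigma_Q)\le\sigma(F_Q)+\eta\,\sigma(Q)$. Hence
$$\sum_{Q\text{ good}}u(Q)\sigma(F_Q)\ge2\eta s.$$

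For $S\subset\Omega$, define the increasing set function
$$N(S)=\sum_{Q\text{ good}}u(Q)\,\mathbf 1_{F_Q\cap S\ne\emptyset}.$$
Let $N_B(S)$ be the same sum restricted to $Q\subset B$. Without an argument, $N$ and $N_B$ mean $N(\mathcal R)$ and $N_B(\mathcal R)$.

We have shown that $\int N(\{x\})\,d\sigma(x)\ge2\eta s$. On the support of $\sigma$ we have $N(\{x\})\le U(x)\le1$. Thus the set $H=\{x\in K:N(\{x\})\ge\eta\}$ has $\sigma(H)\ge\eta s$, and so $\mu(H)\ge\eta m$. By domination,
$$\mathbb P(N\ge\eta)\ge h(H)\ge\eta m.$$
In the other direction, Lemma 8(a) and (13) give
$$\mathbb EN\le\frac D{\eta^2}\sum_Qu(Q)I(\sigma_Q)\le\frac{Ds}{\eta^2}\le\frac m{\eta^2}.$$
The unknown constant $D$ has cancelled. Markov's inequality now gives $\mathbb P(\eta\le N\le2\eta^{-3})\ge\eta m/2$. Therefore
$$\mathbb EN\le Cm,\qquad\mathbb E[Ne^{-2N}]\ge cm.\tag{14}$$

**Step 3: the effect of a single set.** We claim that
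$$\sum_{i,B}p_i(B)\,\mathbb E\Big[\mathbb E\big[N_Be^{-2N}\mid\mathcal F_{i-1}\big]^2\Big]\le8\,\mathbb EN.\tag{15}$$

Let $\phi(t)=1-e^{-t}$ and $\psi=\phi(N)$. For $i\in J$, put
$$\mathcal R^i=\mathcal R_{J\setminus\{i\}},\qquad N^i=N(\mathcal R^i),\qquad\psi^i=\phi(N^i),\qquad w_i=\mathbb E[\psi^i\mid\mathcal F_{i-1}].$$
Write $N=(1-\theta_i)N^i$, with $\theta_i=0$ if $N^i=0$. Let $\mathbb E_i$ denote integration over $A_i$ alone.

A term of $N^i$ is absent from $N$ only if $A_i$ contains the nonempty set $F_Q\cap\mathcal R^i$. Hence $\mathbb E_i\theta_i\le v_i$. Concavity gives $\psi\ge(1-\theta_i)\psi^i$, so $\mathbb E_i(\psi^i-\psi)\le v_i\psi^i$. In particular $\mathbb E\psi^i\le2\mathbb E\psi$. Since $0\le w_i\le1$, it follows that
$$\sum_iv_i^2\,\mathbb Ew_i^2\le\tfrac12\mathbb E\psi.\tag{16}$$

Define
$$q_i(B)=\mathbb E\big[\psi^i-\phi(N(\mathcal R^i\setminus B))\mid\mathcal F_{i-1}\big]\ge0.$$
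By independence, $\mathbb E[\psi\mid\mathcal F_i]=w_i-q_i(K\cap A_i)$. The martingale differences of $\psi$ are therefore $\bar q_i-q_i(K\cap A_i)$, where
$$\bar q_i=\sum_Bp_i(B)q_i(B)=\mathbb E[\psi^i-\psi\mid\mathcal F_{i-1}]\le v_iw_i.$$
Their orthogonality and (16) give
$$\sum_{i,B}p_i(B)\,\mathbb Eq_i(B)^2=\operatorname{Var}\psi+\sum_i\mathbb E\bar q_i^{\,2}\le2\,\mathbb E\psi.\tag{17}$$

Removing $B$ destroys every term with $Q\subset B$, so $N(\mathcal R^i\setminus B)\le N^i-N_B(\mathcal R^i)$. On the event $\{\theta_i\le1/2\}$, it follows that
$$N_Be^{-2N}\le N_B(\mathcal R^i)e^{-N^i}\le\psi^i-\phi(N(\mathcal R^i\setminus B)).$$
Given all the sets other than $A_i$, the event $\{\theta_i>1/2\}$ has probability at most $2v_i$. On that event we use $N_Be^{-2N}\le Ne^{-N}\le\psi\le\psi^i$. Thus
$$\mathbb E[N_Be^{-2N}\mid\mathcal F_{i-1}]\le q_i(B)+2v_iw_i.$$
By (16) and (17), the left side of (15) is at most $8\,\mathbb E\psi\le8\,\mathbb EN$.

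**Step 4: using the sections.** If $s\ge\delta/2$, then $D=m/(16s)\le1/(8\delta)$ and we are done. Assume $s<\delta/2$, and put
$$G_{i,B}=\max\{U_{J_i}^{\sigma_B}(x):x\in B\cap\mathcal R_{J_i}\}.$$
This variable is $\mathcal F_{i-1}$-measurable. Lemma 8(b), applied in each section, and (4) give
$$\sum_{i,B}p_i(B)\,\mathbb EG_{i,B}^2\le CD'I(\sigma)\le CD's.\tag{18}$$
If $Q$ is good and $F_Q$ meets $\mathcal R$, then (4) gives
$$\delta<U(Q)\le s+\sum_{i,\,B\supset Q}p_i(B)\,G_{i,B}.$$
Multiply by $u(Q)e^{-2N}$, sum over these $Q$, and take expectations:
$$\frac\delta2\,\mathbb E[Ne^{-2N}]\le\sum_{i,B}p_i(B)\,\mathbb E\big[G_{i,B}N_Be^{-2N}\big].$$
Condition each term on $\mathcal F_{i-1}$ and apply Cauchy–Schwarz. By (14), (15) and (18),
$$cm\le C(D'sm)^{1/2}\le Cm\,(D'/D)^{1/2}.$$
Hence $D\le CD'$. ∎

Lemmas 5 and 6, with $d$ applications of Proposition 9, give $D(K,J)\le C$ for every system. This proves Theorem 4.

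## 7. Proofs of the covering theorems

### Convex grains are regular

For a grain $g$, let $\|\cdot\|_g$ be the norm with open unit ball $g-g$. A chord of $g$ parallel to $z\ne0$ has length $\ell\le|z|/\|z\|_g$. The part of this chord outside $g+z$ has length $\min(\ell,|z|)$. Integrating over chords gives
$$|g\setminus(g+z)|\ge|g|\min(1,\|z\|_g).\tag{19}$$

Next put the centroid of $g$ at $0$. Minkowski's classical inclusion $-g\subset dg$ gives $g-g\subset(d+1)g$. Let $S$ have $\|\cdot\|_g$-diameter $\rho\le2^d$, fix $x\in S$, and put $t=(d+1)\rho$. If $\xi+g$ meets $S$, then $x-\xi\in(1+t)g$. If $t<1$ and $x-\xi\in(1-t)g$, then $S\subset\xi+g$. Therefore
$$|\{\xi:\xi+g\text{ cuts }S\}|\le\big((1+t)^d-(1-t)_+^d\big)|g|\le C_d\,\rho\,|g|.\tag{20}$$

Suppose that the law of $A_j$, restricted to nonempty sets, is the image of a measure $f_j(\xi)\,d\xi$ on $\Omega-g_j$ under $\xi\mapsto\Omega\cap(\xi+g_j)$. Suppose also that $\Theta^{-2}b_j\le f_j\le b_j$ for some constants $b_j>0$. Then (19) and (20) give (R1)–(R3), with $\|\cdot\|_j=\|\cdot\|_{g_j}$, $v_j=b_j|g_j|$ and $\Gamma=\Gamma(d,\Theta)$.

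### Three elementary facts

**(i) Discretization.** Let $g^\varepsilon$ be the interior of the convex hull of $\{p\in\varepsilon\mathbb Z^d:B(p,\varepsilon)\subset g\}$. It is a grain or is empty. It satisfies $g^\varepsilon+B(0,\varepsilon)\subset g$, and $|g\setminus g^\varepsilon|\to0$ as $\varepsilon\to0$. Let $\Omega_\varepsilon\subset K$ be finite, with every point of $K$ at distance less than $\varepsilon$ from it. If translates of the shrunken grains cover $\Omega_\varepsilon$, then the same translates of the original grains cover $K$.

**(ii) Monotone limits.** If continuous kernels $k_n\ge1$ increase to $k$, then $\operatorname{Cap}_{k_n}(K)$ decreases to $\operatorname{Cap}_k(K)$. To see this, take a weak limit point $\sigma$ of minimizers for the $k_n$. For each fixed $l$, the $k_l$-energy of $\sigma$ is at most the limit of the minimal energies. Now let $l\to\infty$.

**(iii) Averaging.** The continuous kernels used below are exponentials of positive semidefinite kernels, and so are positive semidefinite. Their energies are therefore convex. For a translation-invariant kernel, convolution with a probability measure cannot increase the energy. This passes to increasing limits.

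### Proof of Theorem 1

Approximate $\nu$ from below by finite measures, each carried by grains inside a fixed ball. The corresponding kernels are continuous and increase to $k$. Since $K$ is compact and grains are open, the hitting probabilities decrease to $\mathbb P(\mathcal R\cap K\ne\emptyset)$. By (ii), we may assume that $\nu$ itself is such a measure.

For a probability measure $\sigma$ on $K$, the variable $\sigma(\mathcal R)/\mathbb P(0\in\mathcal R)$ has mean $1$ and second moment $\iint k\,d\sigma\,d\sigma$. Cauchy–Schwarz gives the lower bound.

For the upper bound, fix $\varepsilon>0$. The map $g\mapsto g^\varepsilon$ takes finitely many values. Let $g_1,\dots,g_p$ be the nonempty values of positive $\nu$-mass, and let $\lambda_1,\dots,\lambda_p$ be their masses. Choose a cube $W$ containing every $K-g_l$.

Split the Poisson process of translations of $g_l$ in $W$ into $n$ independent processes of intensity $\lambda_l/n$. From each nonempty process, keep one uniformly chosen point. This produces $pn$ independent random subsets of $\Omega_\varepsilon$ of the form considered above, with constant densities
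$$b_l=\big(1-e^{-\lambda_l|W|/n}\big)/|W|.$$
Here $\sum v_j^2=O(1/n)$. For large $n$, Theorem 4 and (i) give
$$\mathbb P(\mathcal R\cap K\ne\emptyset)\le C_d\operatorname{Cap}_{k_{\varepsilon,n}}(K),\qquad\log k_{\varepsilon,n}(x,y)=\sum_lnb_l\,|g_l\cap(g_l+x-y)|.$$
Let $n\to\infty$ and then $\varepsilon\to0$. We have $nb_l\to\lambda_l$ and $\int|g\setminus g^\varepsilon|\,d\nu\to0$. So $\log k_{\varepsilon,n}\to\log k$ uniformly, which proves the upper bound.

Return to general $\nu$. If $k(0,\cdot)$ is integrable on the unit ball, then Lebesgue measure on a small ball has finite energy. Hence $\mathcal R\ne\emptyset$ with positive probability.

Conversely, if $\mathcal R\ne\emptyset$ with positive probability, the upper bound provides a compactly supported probability measure of finite energy. Convolve it with the uniform law on a sufficiently large ball. The result has finite energy by (iii), and has constant positive density on $B(0,2)$. Thus $\int_{|z|<1}k(0,z)\,dz<\infty$. ∎

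### Proof of Theorem 2

The event $\{K\subset\limsup A_n\}$ says that every tail $(A_n)_{n\ge m}$ covers $K$. It has probability $0$ or $1$ by Kolmogorov's law. Deleting finitely many indices changes $k$ by a bounded factor.

*Statement 1, when $\sum|g_n|^2<\infty$.* Put $v_n=\Theta|g_n|$, and take any $m$ with $\sum_{n\ge m}v_n^2\le1/4$.

Suppose that a probability measure $\sigma$ on $K$ has finite energy. The computation proving (1) shows that the mean-one variables
$$\int\prod_{j=m}^n\frac{\mathbf 1_{x\notin A_j}}{\mathbb P(x\notin A_j)}\,d\sigma(x)$$
have second moments at most $5\iint k\,d\sigma\,d\sigma$. By Cauchy–Schwarz and compactness, the tail fails to cover $K$ with positive probability. So the covering event has probability $0$.

Suppose instead that $\operatorname{Cap}_k(K)=0$. By splitting $K$ into finitely many compact sets, we may assume that it lies in an axis-parallel cube of side less than $1-a$. Lift this cube to $\mathbb R^d$. Each $K-g_j$ lies in a cube of side less than $1$. Hence the traces of the $A_j$ have the Euclidean form considered above, with $b_j=\Theta$.

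Apply Theorem 4 to $g_m^\varepsilon,\dots,g_n^\varepsilon$ on $\Omega_\varepsilon$. Let $\varepsilon\to0$ and then $n\to\infty$, using (i) and (ii). The probability that the tail fails to cover $K$ is $0$. This holds for every large $m$.

*Statement 1, when $\sum|g_n|^2=\infty$.* For every probability measure $\sigma$,
$$\iint\log k\,d\sigma\,d\sigma=\sum_n\mathbb E\,\sigma(A_n)^2\ge\Theta^{-2}\sum_n|g_n|^2=\infty.$$
So all capacities vanish, and we must show that every tail covers the torus.

For each $m$ there are arbitrarily small $t$ such that at least $t^{-3/2}$ indices $n\ge m$ have $|g_n|\ge t$. Otherwise the sum of squares would converge. Each such grain lies in a unit cube, so by John's ellipsoid theorem it contains a ball of radius $ct$. Shrinking $g_n$ by the factor $1/2$ about the centre of this ball gives $g_n'$ with $g_n'+B(0,ct/2)\subset g_n$. A union bound over a $ct/2$-net shows that the probability of non-covering is at most
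$$Ct^{-d}\exp\big(-2^{-d}\Theta^{-1}t^{-1/2}\big),$$
which tends to $0$.

*Statement 2.* By (iii), Haar measure minimizes the energy on $\mathbb T^d$. Apply statement 1.

*Statement 3.* The proof of statement 1 applies with $r_n^d$ in place of $|g_n|$, and with radii $r_n-\varepsilon$ for the shrunken sets. Only regularity needs checking.

Discard finitely many balls, so that all radii are small. Work in one of finitely many charts in which $|x-y|\le\operatorname{dist}(x,y)\le2|x-y|$. For $r=r_n$, take $\|z\|_n=|z|/(2r)$ and $v_n=Cr^d$, where constants now depend on the manifold and on $\Theta$. Then (R1) holds.

If $B(\xi,r)$ cuts a set $S\ni x$ of geodesic diameter $\rho\le2^{d+2}r$, then $|\operatorname{dist}(\xi,x)-r|\le\rho$. Such $\xi$ occupy volume at most $Cr^{d-1}\rho$. This gives (R3).

For (R2), put $\rho=\operatorname{dist}(x,y)$. If $\rho\ge2r$, then $B(x,r)$ and $B(y,r)$ are disjoint. If $\rho<2r$, consider the points $\xi$ with $r-\rho/2<\operatorname{dist}(\xi,x)<r$ whose direction from $x$ makes an angle of at least $2\pi/3$ with the direction of $y$. They occupy volume at least $cr^{d-1}\rho$. The function $\operatorname{dist}(\xi,\cdot)$ is geodesically convex near $\xi$, so the first variation formula gives
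$$\operatorname{dist}(\xi,y)\ge\operatorname{dist}(\xi,x)+\rho/2>r.$$
This proves (R2). ∎

### Proof of Corollary 3

If $\lambda=\|z\|_g<1$, write $z=\lambda(p-q)$ with $p,q\in\bar g$. Then $(1-\lambda)g+\lambda p\subset g\cap(g+z)$. Together with (19), this gives
$$(1-d\|z\|_g)_+\le\frac{|g\cap(g+z)|}{|g|}\le(1-\|z\|_g)_+.$$
By the hypothesis and John's theorem, $\|z\|_{g_n}$ is comparable to $|z|\,|g_n|^{-1/d}$, uniformly in $n$. Discard finitely many grains so that all diameters are less than $1/2$, and let $G(t)$ be the sum in the corollary. For $z\in[-1/2,1/2]^d$, the exponent in Theorem 2(2) lies between $G(C|z|)$ and $G(c|z|)$. The function $G$ is bounded outside every neighbourhood of $0$. Polar coordinates and rescaling finish the proof. ∎

### Some regularity of the intensity is necessary

Theorem 1 does not extend to arbitrary Poisson intensities, even for discs in the plane. Let $K$ be the vertex set of a regular $n$-gon. For each vertex, give intensity $1$ to a disc containing all the other vertices but not that one.

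The set $K$ is not covered if exactly one of these discs appears, which has probability $n(1-e^{-1})e^{1-n}$. The second-moment kernel is at least $e^{n-2}$ on $K\times K$, so the capacity is at most $e^{2-n}$. The ratio of the non-covering probability to the capacity is therefore unbounded.
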